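\documentclass[a4paper,11pt]{article}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\usepackage{fullpage}
\usepackage[hidelinks]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\DeclareMathOperator{\ALG}{ALG}
\DeclareMathOperator{\OPT}{OPT}
\DeclareMathOperator{\tow}{tow}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\eps}{\varepsilon}

\begin{document}
\title{Competitive Algorithms for Generalized $k$-Server in All Metrics}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
In the generalized $k$-server problem, $k$ servers move in separate metric spaces. A request names one point in each space, and at least one of these points must be visited. Whether a competitive ratio depending only on $k$ is achievable has been open for every $k\geq 3$, even on lines. Bansal, Eli\'a\v{s}, Koumoutsos and Nederlof obtained such ratios when all the spaces are uniform.

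We remove the assumption on the spaces and give a deterministic $f(k)$-competitive algorithm for arbitrary metrics, where $f(k)$ is a tower of twos of height $k+3$. This height is optimal up to an additive constant, even on lines, and on general metrics even for randomized algorithms. We also show that on uniform metrics the deterministic ratio is $\omega(2^k)$, so the known bound $O(k2^k)$ cannot be improved to $O(2^k)$.
\end{abstract}

\section{Introduction}

The \emph{generalized $k$-server problem} of Koutsoupias and Taylor~\cite{KT04} is played in metric spaces $(M_1,d_1),\dots,(M_k,d_k)$, each containing one server. A \emph{configuration} is a point of $X=M_1\times\dots\times M_k$, and going from $x$ to $y$ costs $d(x,y)=\sum_i d_i(x_i,y_i)$. A \emph{request} is also a point $r\in X$. We say that $x$ \emph{satisfies} $r$ if $x_i=r_i$ for some $i$, and that $x$ \emph{fails} $r$ otherwise. An online algorithm starts at a configuration $o$ and must satisfy each request before it sees the next. It is $\rho$-competitive if its expected cost on every fixed request sequence is at most $\rho\cdot\OPT$ plus a constant, where $\OPT$ is the optimal offline cost.

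Taking $k$ copies of one space and requests $(r,\dots,r)$ gives the $k$-server problem~\cite{MMS90}. Scaling the copies by different factors gives the \emph{weighted $k$-server problem}~\cite{FR94}. For both the weighted and the generalized problem, the basic question is whether the competitive ratio is bounded by a function of $k$; see \cite{Sit14,BEK17,BEKN18}.

\subsection{Previous Work}

\paragraph{The $k$-server problem.}
Here the deterministic ratio is at least $k$~\cite{MMS90}. The Work Function Algorithm achieves $2k-1$~\cite{KP95}, and a recent preprint of Coester, Koutsoupias and Zbysi\'nski~\cite{CKZ26} improves this to $k$. For the $k$-taxi problem, a different extension, a ratio depending only on $k$ was recently obtained by Coester, Huang and Poon~\cite{CHP26}.

\paragraph{The generalized $k$-server problem.}
For more than two servers, the known bounds come from \emph{uniform metrics}, where distinct points are at distance $1$, and \emph{weighted uniform metrics}, where this distance depends on the space.

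\paragraph{Lower Bounds:}
The deterministic ratio is at least $2^k-1$ on uniform metrics~\cite{KT04} and $2^{2^{\Omega(k)}}$ on weighted uniform metrics~\cite{BEK17}. To our knowledge, nothing stronger was known for general metrics.

\paragraph{Upper Bounds:}
Sitters and Stougie~\cite{SS06} gave a competitive algorithm for two servers in arbitrary spaces; see also~\cite{Sit14}. For general $k$, Bansal, Eli\'a\v{s}, Koumoutsos and Nederlof~\cite{BEKN18} proved the deterministic bounds $O(k2^k)$ on uniform metrics and $2^{2^{k+3}}$ on weighted uniform metrics, and the randomized bound $O(k^3\log k)$ on uniform metrics. After progress in \cite{BJS19,BMC26}, Hwang~\cite{Hwa26} showed that the randomized ratios in these two settings are $\Theta(k\log k)$ and $2^{\Theta(k)}$.

\subsection{Our Results}

Let $\tow(0)=1$ and $\tow(j+1)=2^{\tow(j)}$. Our main theorem answers the question above.

\begin{theorem}\label{thm:main}
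For every $k$ and all metric spaces $M_1,\dots,M_k$, the generalized $k$-server problem has a deterministic online algorithm of cost at most $\tow(k+3)\cdot\OPT$.
\end{theorem}

The spaces may be infinite and unbounded. In particular, weighted $k$-server has an $f(k)$-competitive algorithm on every metric space. We make no claim about running time.

The proof has two parts. One is a randomized algorithm that is allowed to fail each request with a small probability.

\begin{theorem}\label{thm:rand}
For all metric spaces $M_1,\dots,M_k$ and every $\delta\in(0,1)$, there is a randomized online algorithm with the following guarantee. On any fixed sequence $r^1,r^2,\dots$, its configuration $Y_t$ after request $t$ takes finitely many values and fails $r^t$ with probability at most $\delta$. Its expected cost is at most $(17k/\delta)^{4k+10}\cdot\OPT$.
\end{theorem}

The other part is a rounding procedure. When $\delta$ is small enough in terms of $k$, it converts such an algorithm into a deterministic one that never fails. The tower arises only in the rounding, and it cannot be avoided.

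\begin{theorem}\label{thm:lb}
If $M_1=\dots=M_k=\R$, every deterministic algorithm has competitive ratio at least $\tow(k-1)$. For suitable choices of $M_k$, the deterministic ratio is at least $\tow(k)/4$ and the randomized ratio is $\Omega(\tow(k-1)^2)$.
\end{theorem}

So the optimal ratio $\rho_k$ on general metrics satisfies $\log^*\rho_k=k\pm O(1)$, with or without randomization.

Our last result concerns uniform metrics. One might expect the $O(k2^k)$ bound of~\cite{BEKN18} to be improvable to $O(2^k)$, in line with the lower bound of~\cite{KT04}. This is false.

\begin{theorem}\label{thm:unif}
On uniform metrics, the deterministic competitive ratio is at least $2^{k+\Omega(\sqrt{\log\log k})}$.
\end{theorem}

The proof uses a counterexample to Keller's conjecture on cube tilings. We do not determine the exact order of the ratio on uniform metrics. Theorems~\ref{thm:lb} and~\ref{thm:unif} are proved in the Appendix.

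\section{Deterministic algorithm for general metrics}\label{sec:det}

This section derives Theorem~\ref{thm:main} from Theorem~\ref{thm:rand}.

\paragraph{High-level idea.}
We maintain a \emph{center} $s$ of the distribution of the randomized algorithm. If $s$ has probability more than $\delta$, it must satisfy the request. Otherwise we find a part of the distribution that is spread out in some coordinates and fairly close to $s$ in all others. A coordinate that is spread out rarely satisfies a request, so we drop it and recurse. We stop once the distribution has moved far enough to pay for the recursive call.

Dropping a server with no popular location is in the spirit of \cite{FR94,BEKN18}. The choice of a maximal dense set below is borrowed from proofs of the sunflower lemma, e.g.~\cite{ALWZ21}.

\paragraph{Notation and Preliminaries.}
We write $[k]=\{1,\dots,k\}$, and $B(x,\rho)$ for a closed ball. Let $\delta_1=1/3$, and for $k\geq2$ let
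\[
\theta_k=\frac{\delta_{k-1}}{k+2},\qquad \gamma_k=\exp(-7\theta_k^{-k}),\qquad \delta_k=\gamma_k\theta_k .
\]

\begin{theorem}\label{thm:round}
Let $Y_0=o$, and let $Y_1,Y_2,\dots$ be random configurations, each taking finitely many values, with $\Pr[Y_t\text{ fails }r^t]\leq\delta_k$ for all $t\geq 1$. There is a deterministic online algorithm that starts at $o$, learns $r^t$ and the joint law of $Y_1,\dots,Y_t$ at time $t$, and satisfies every request. Its cost is at most $\delta_k^{-3}L$, where $L=\sum_t\E\, d(Y_{t-1},Y_t)$.
\end{theorem}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
The case $k=1$ is trivial. For $k\geq2$, apply Theorem~\ref{thm:round} to the algorithm of Theorem~\ref{thm:rand} with $\delta=\delta_k$. The law of $Y_1,\dots,Y_t$ is determined by $r^1,\dots,r^t$, so we obtain a deterministic online algorithm. With $a_k=1/\delta_k$, its ratio is at most $a_k^3(17ka_k)^{4k+10}\leq a_k^{20k}$.

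We check that $a_k^{20k}\leq\tow(k+3)$. Since $a_2=12e^{1008}<2^{1458}$, we have $a_2^{40}<2^{65536}=\tow(5)$. For $k\geq3$ we have $a_{k-1}\geq240k$, and so by induction
\[
\log_2\bigl(a_k^{20k}\bigr)\leq 240k\,\theta_k^{-k}\leq a_{k-1}^{2k+1}\leq a_{k-1}^{20(k-1)}\leq\tow(k+2).\qedhere
\]
\end{proof}

We prove Theorem~\ref{thm:round} by induction on $k$. For $k=1$ the server follows the requests. Put $r^0=o$. With probability at least $1/3$ we have both $Y_{t-1}=r^{t-1}$ and $Y_t=r^t$, so the cost is at most $3L$. From now on $k\geq2$, $\theta=\theta_k$ and $\gamma=\gamma_k$.

Let $\mu_t$ be the law of $Y_t$, and define
\[
\varphi(u)=\frac1{\gamma+u}-\frac1{\gamma+1},\qquad
\Psi_t(x)=\int_0^\infty\varphi\bigl(\mu_t(B(x,\rho))\bigr)\,d\rho .
\]
On $[0,1]$, the function $\varphi$ is decreasing and $\gamma^{-2}$-Lipschitz, with $\varphi(0)\leq1/\gamma$ and $\varphi(1)=0$. Hence $\Psi_t$ is finite and nonnegative, $\Psi_0(o)=0$, and
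\begin{equation}\label{eq:psi}
|\Psi_t(x)-\Psi_{t'}(x)|\leq\gamma^{-2}\,\E\,|d(x,Y_t)-d(x,Y_{t'})|\leq\gamma^{-2}\,\E\, d(Y_t,Y_{t'}).
\end{equation}

\subsection{Algorithm Description}

The algorithm works in phases. Suppose that a phase starts with request $t$, and let $s'$ be the previous center (initially $o$). Let $V_i$ consist of $s'_i$ and the possible values of the $i$th coordinate of $Y_t$, and let $V=\prod_iV_i$. This set is finite.

\begin{enumerate}
\item Move to a new center $s\in V$ that minimizes $\Psi_t(s)+d(s',s)$.
\item If $\mu_t(s)>\gamma$, serve $r^t$ at $s$ and end the phase. Otherwise call the phase \emph{recursive} and continue.
\item Define a measure $\nu$ on $V$ by
\[
\nu(y)=g(y)\mu_t(y),\qquad g(y)=\frac1{\gamma+\mu_t\{x: d(s,x)<d(s,y)\}} .
\]
For $I\subseteq[k]$ and $z\in V$, let
\[
b(I,z)=\sum_{i\in I}d_i(s_i,z_i),\qquad
A(I,z)=\Bigl\{y\in V: d_i(y_i,z_i)\leq\frac{\gamma\, b(I,z)}{k}\text{ for all }i\in I\Bigr\}.
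\]
Call $(I,z)$ \emph{dense} if $\nu(A(I,z))\geq7\theta^{|I|-k}$. Choose a dense pair with $|I|$ maximum, and put $A=A(I,z)$, $b=b(I,z)$ and $\sigma=\gamma b/k$.
\item Let $Q$ be the probability measure with density $g(Y_t)\one[Y_t\in A]/\nu(A)$ with respect to the original one. The phase consists of the requests $t'\geq t$ for which
\begin{equation}\label{eq:phase}
\sum_{t<j\leq t'}\E_Q\,d(Y_{j-1},Y_j)\leq\theta\sigma/2 .
\end{equation}
Serve them with the servers in $I$, by running the algorithm for $|I|$ servers from $(s_i)_{i\in I}$. Its input is the $I$-coordinates of these requests and of $Y_t,Y_{t+1},\dots$, with the law given by $Q$. When a request violating \eqref{eq:phase} arrives, return to $s$ and start a new phase with that request.
\end{enumerate}

\subsection{Analysis}

In Step~2 the center satisfies $r^t$, because $\gamma>\delta_k$. To justify Steps~3 and~4, we show that $\nu$ has large total mass, but little mass in any ball that is small compared with its distance from $s$.

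\begin{lemma}\label{lem:center}
In a recursive phase, $\nu(V)\geq7\theta^{-k}$, and $\nu\bigl(B(z,\gamma\, d(s,z))\bigr)\leq6$ for all $z\in V$.
\end{lemma}
\begin{proof}
Suppose that a sphere around $s$ has $\mu_t$-mass $m$, and that the points closer to $s$ have mass $m'$. Then the sphere has $\nu$-mass $m/(\gamma+m')\geq\int_{m'}^{m'+m}du/(\gamma+u)$. Summing over the spheres gives $\nu(V)\geq\ln(1/\gamma)=7\theta^{-k}$.

For $z=s$, the second claim holds as $\nu(s)=\mu_t(s)/\gamma\leq1$. So let $D=d(s,z)>0$, and put $v=\mu_t(B(z,\gamma D))$ and $F(\rho)=\mu_t(B(s,\rho))$. Split the integral defining $\Psi_t(z)$ at $\gamma D$ and $3D/2$, and use $B(z,\rho)\supseteq B(s,\rho-D)$ on the last part. This gives
\[
\Psi_t(z)\leq D+\frac{3D}2\varphi(v)+\int_{D/2}^\infty\varphi(F(\rho))\,d\rho .
\]
Also,
\[
\Psi_t(s)\geq\frac D2\varphi(F(D/2))+\int_{D/2}^\infty\varphi(F(\rho))\,d\rho .
\]
By Step~1 and the triangle inequality, $\Psi_t(s)\leq\Psi_t(z)+D$. Therefore $\varphi(F(D/2))\leq4+3\varphi(v)$, which implies
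\[
\frac1{\gamma+F(D/2)}\leq3+\frac3{\gamma+v}.
\]
Every $y\in B(z,\gamma D)$ has $d(s,y)>D/2$, so $g(y)$ is at most the left-hand side. The ball thus has $\nu$-mass at most $3v+3v/(\gamma+v)\leq6$.
\end{proof}

By the first claim, $(\emptyset,s)$ is dense, so a dense pair exists. By the second, $I\neq[k]$, because $A([k],z)\subseteq B(z,\gamma\,d(s,z))$. Since $\nu(A)\geq1$, we also get that
\begin{equation}\label{eq:density}
\text{the density of $Q$ is at most }1/\gamma .
\end{equation}

\begin{lemma}\label{lem:drop}
For each request $t'$ of a recursive phase, with $Q$-probability at least $1-\delta_{k-1}$ the configuration $Y_{t'}$ agrees with $r^{t'}$ in some coordinate of $I$.
\end{lemma}
\begin{proof}
Fix $i\notin I$ and $p\in V_i$, and let $z'$ be $z$ with its $i$th coordinate replaced by $p$. As $b(I\cup\{i\},z')\geq b$, the set $\{y\in A:d_i(y_i,p)\leq\sigma\}$ is contained in $A(I\cup\{i\},z')$. By the maximality of $|I|$, its $\nu$-mass is less than $7\theta^{|I|+1-k}\leq\theta\nu(A)$. Now, any ball of radius $\sigma/2$ in $M_i$ that meets $V_i$ lies in a ball of radius $\sigma$ around a point of $V_i$. Hence
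\[
Q\bigl[d_i((Y_t)_i,r^{t'}_i)\leq\sigma/2\bigr]\leq\theta\qquad\text{for every }i\notin I.
\]
By \eqref{eq:phase} and Markov's inequality, $Q[d(Y_t,Y_{t'})>\sigma/2]\leq\theta$; if $\sigma=0$, this probability is zero. By \eqref{eq:density}, $Q[Y_{t'}\text{ fails }r^{t'}]\leq\delta_k/\gamma=\theta$.

These events have total probability at most $(k+2)\theta=\delta_{k-1}$. If none occurs, $Y_{t'}$ satisfies $r^{t'}$ and differs from it in every coordinate outside $I$.
\end{proof}

In particular $I\neq\emptyset$. As $\delta_{k-1}\leq\delta_{|I|}$, the inductive hypothesis applies in Step~4, and every request is served.

\begin{proof}[Proof of Theorem~\ref{thm:round}]
It remains to bound the cost. Step~1 ensures $d(s',s)\leq\Psi_t(s')-\Psi_t(s)$. Summing over the phases and using \eqref{eq:psi}, we see that the center moves at most $\gamma^{-2}L$ in total.

Consider a recursive phase. In the coordinates of $I$, each point of $A$ is within distance $b+(k-1)\sigma$ of $s$. By \eqref{eq:phase}, the process given to the recursive call therefore has expected length at most $b+k\sigma\leq2b$, including its first step from $s$. So the call and the return to $s$ together cost at most $4b\,\delta_{k-1}^{-3}$.

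If the next phase starts at time $t'$, then \eqref{eq:phase} is violated at $t'$, and \eqref{eq:density} gives
\[
\sum_{t<j\leq t'}\E\, d(Y_{j-1},Y_j)\geq\frac{\gamma\theta\sigma}2=\frac{\gamma^2\theta}{2k}\,b\geq\gamma^3b .
\]
The intervals $(t,t']$ are disjoint, so the values $b$ of these phases sum to at most $\gamma^{-3}L$.

Suppose that the last phase is recursive. By \eqref{eq:density}, $\Pr[Y_t\in A]\geq\gamma$, and on this event $d(s,Y_t)\geq b-k\sigma\geq b/2$. On the other hand, $\E\, d(s,Y_t)\leq d(s,o)+L\leq2\gamma^{-2}L$. Thus $b\leq4\gamma^{-3}L$ for this phase.

The total cost is at most $\gamma^{-2}L+20(\gamma\delta_{k-1})^{-3}L\leq(k+2)^3(\gamma\delta_{k-1})^{-3}L=\delta_k^{-3}L$.
\end{proof}

\section{Randomized algorithm with small failure probability}\label{sec:rand}

We turn to Theorem~\ref{thm:rand}.

\paragraph{High-level idea.}
We replace each request by several \emph{tasks}, which may be failed for a penalty. In each space we maintain a bounded set of candidate points. It moves slowly, and it usually contains the point where the optimum serves the task. On the product of these sets we follow the minimizer of a randomly perturbed work function. The expected penalty turns out to be a small fraction of the total weight of the tasks, plus a multiple of $\OPT$. So we can afford to repeat each request until it is failed with probability at most $\delta$.

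The candidate sets combine randomized purchases, as in~\cite{Mey01}, with a tree analogue of the counters of Misra and Gries~\cite{MG82}. The perturbation is modelled on following the perturbed leader~\cite{KV05} and on the functional Steiner point~\cite{Sel20}. Paying more movement to obtain nearly optimal penalties goes back at least to~\cite{BB00}.

\subsection{Candidate Sets}

In this subsection $(M,d)$ is a single metric space with a starting point $o$, and $d_H$ is the Hausdorff distance.

\begin{lemma}\label{lem:net}
Let $\eps\in(0,1)$ and $n=\lceil4/\eps^2\rceil$. There is a randomized online procedure that reads points $r_1,r_2,\dots\in M$ with weights $h_1,h_2,\dots>0$ and maintains nonempty sets $P_j\subseteq\{o,r_1,\dots,r_j\}$ of size at most $n$, with $P_0=\{o\}$. For every fixed input of total weight $T$ and every fixed path $o=a_0,a_1,\dots$ in $M$,
\begin{align}
\E\sum_jd_H(P_{j-1},P_j)&\leq3nT,\label{eq:netmove}\\
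\E\sum_jh_j\one[a_j=r_j\notin P_j]&\leq2\eps T+\sum_jd(a_{j-1},a_j).\label{eq:netmiss}
\end{align}
\end{lemma}

\begin{proof}
\emph{The state.} We keep a clock $c$, initially $0$, and a rooted tree. Each node $v$ has a location $z_v\in M$ and a time stamp $t_v\leq c$. Initially there is only the root, with location $o$ and stamp $0$. We regard each edge as a segment whose length is the difference of the stamps of its ends, so that $v$ has depth $t_v$. Every point of the tree counts as its own ancestor and descendant.

We also keep a \emph{live part} $S$. This is a closed subset of the tree that contains all ancestors of its points, and initially it is the root. A \emph{tip} is a point of $S$ with no other descendant in $S$. Each tip has a \emph{representative}, which is a node descending from it. The set $P$ consists of the locations of the representatives. Finally, for $x\in M$ let
\[
u(x)=\min_v\bigl(\eps(c-t_v)+d(z_v,x)\bigr),
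\]
where $v$ ranges over all nodes, live or not.

\smallskip
\emph{The update.} On reading $(r,h)$, let $p$ be a node attaining $u(r)$, and let $\pi=h+u(r)$. With probability $1-h/\pi$ do nothing. Otherwise make a \emph{purchase} of \emph{price} $\pi$, as follows.
\begin{enumerate}
\item Increase $c$ by $\pi$. Keep in $S$ only the root and the points that have a descendant in $S$ at distance $\pi$. Each new tip inherits the representative of one old tip descending from it.
\item If $S$ now has $n$ tips, stop and call the purchase \emph{void}. Otherwise give $p$ a new child with location $r$ and stamp $c$, and add its path to the root to $S$. The new node is a tip and represents itself.
\end{enumerate}
Step~1 does not increase the number of tips, and Step~2 adds at most one. So $|P|\leq n$. The clock advances by $h$ in expectation, so its final value $c^*$ has $\E\,c^*=T$.

\smallskip
\emph{Two invariants.} A node is live when created, and $S$ recedes no faster than the clock advances. Thus
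\begin{equation}\label{eq:anc}
\text{each node $v$ has an ancestor in $S$ of depth at least }2t_v-c .
\end{equation}
Next, let $w$ be the lowest common ancestor of nodes $v$ and $y$. The edges between $v$ and $y$ were created by distinct purchases made after $w$ was created. The locations of the ends of each edge are at distance at most the price of its purchase. Hence $d(z_v,z_y)\leq c-t_w$. Taking for $y$ a representative that descends from the ancestor in \eqref{eq:anc}, we get
\begin{equation}\label{eq:near}
d(z_v,P)\leq2(c-t_v)\qquad\text{for each node }v.
\end{equation}

\emph{Movement.} Just before a purchase, \eqref{eq:near} gives $d(r,P)\leq d(r,z_p)+2(c-t_p)\leq2\pi/\eps$. Suppose that a node $y$ ceases to be a representative in this purchase; this happens to $y$ at most once. Just afterwards, $d(z_y,P)\leq2(c-t_y)$, and $c-t_y$ is the total price of the purchases that began with $y$ as a representative. Each purchase begins with at most $n$ representatives. So the Hausdorff distances sum to at most $(2/\eps+2n)c^*\leq3nc^*$, which proves \eqref{eq:netmove}.

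\smallskip
\emph{Void purchases.} By \eqref{eq:anc} for the node $p$, Step~2 adds length at most $2(c-t_p)\leq2(\pi+\pi/\eps)\leq4\pi/\eps$ to $S$, where $c$ is the updated clock. In a void purchase there are $n\geq2$ tips after Step~1, so none is the root. Below each of them a segment of length $\pi$ has been removed, and these segments are disjoint. So a void purchase removes length at least $n\pi$. The void purchases therefore have total price at most $4c^*/(\eps n)\leq\eps c^*$.

\smallskip
\emph{Misses.} We use the potential $u(a)$, where $a$ is the current point of the path. It is nonnegative and starts at $0$. Moving from $a_{j-1}$ to $a_j$ raises it by at most $d(a_{j-1},a_j)$. A purchase raises it by at most $\eps\pi$, for an expected total of at most $\eps T$.

Consider a step with $a_j=r_j$, and condition on the past. This determines whether a purchase would be void. If it would, then $h_j$ equals the expected price of void purchases in this step. If not, a purchase puts $r_j$ in $P$ and resets the potential to $0$. In that case
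\[
h_j\Pr[r_j\notin P_j]\leq h_j\Bigl(1-\frac{h_j}\pi\Bigr)=\frac{h_j}\pi\,u(r_j),
\]
which is the expected drop of the potential. Summing over both kinds of steps gives \eqref{eq:netmiss}.
\end{proof}

We also need a random function that separates the candidate points and changes slowly with them.

\begin{lemma}\label{lem:noise}
Let $P_0=\{o\},P_1,P_2,\dots$ be a fixed sequence of nonempty subsets of $M$ of size at most $n$, revealed online. One can maintain random functions $\psi_j:M\to\R$, with $\psi_0=0$, such that
\begin{enumerate}[(i)]
\item $\psi_j$ is $\frac12$-Lipschitz;
\item $|\psi_j(x)-\psi_{j-1}(x)|\leq d_H(P_{j-1},P_j)$ for all $x\in M$;
\item for distinct $x,y\in P_j$, the variable $\psi_j(x)-\psi_j(y)$ has density at most $8n^2/d(x,y)$.
\end{enumerate}
\end{lemma}
\begin{proof}
Keep the current set as a list $p_0,\dots,p_m$, where $m<n$. Each entry $p_l$ with $l\geq1$ carries an independent variable $\xi_l$, uniform on $[0,\frac1{4n}]$. Put
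\[
f_l(x)=d(x,\{p_0,\dots,p_l\}),\qquad g_l=f_{l-1}-f_l,\qquad\psi=\sum_{l=1}^m\xi_lg_l .
\]
Each $g_l$ is $2$-Lipschitz, which gives (i).

Suppose that the next set $P'$ is at Hausdorff distance $H$. First move each entry, with its variable, to a nearest point of $P'$. Each $g_l$ changes by at most $2H$, so $\psi$ changes by at most $H/2$. Next delete the entries that repeat an earlier entry, which does not change $\psi$. Finally append the remaining points of $P'$ with fresh variables. Each of them is within $2H$ of an earlier entry, so its function $g_l$ takes values in $[0,2H]$. This changes $\psi$ by at most another $H/2$, and (ii) follows.

For (iii), let $D=d(x,y)$ and $\kappa=D/(2n)$. It suffices to find $l$ with $|g_l(x)-g_l(y)|\geq\kappa$, since conditioning on the other variables then bounds the density by $4n/\kappa$. Suppose there is no such $l$. We show by downward induction that $f_l(x),f_l(y)\leq(m-l)\kappa$. This holds for $l=m$. If it holds for some $l\geq1$, both values are less than $D/2$. The point $p_l$ is at distance at least $D/2$ from one of the two points, say $x$. Then $g_l(x)=0$, and so $g_l(y)<\kappa$, which gives the claim for $l-1$. For $l=0$ we obtain $D\leq f_0(x)+f_0(y)\leq2m\kappa<D$, a contradiction.
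\end{proof}

\subsection{Algorithm Description}

We return to the product space $X$ and set
\[
\eps=\frac\delta{8k},\qquad n=\lceil4/\eps^2\rceil,\qquad\eta=\frac\delta{48nk}.
\]
Task $j$ consists of a request $q^j$ and a weight $h_j>0$. Its \emph{penalty} at $x\in X$ is $e_j(x)=h_j\one[x\text{ fails }q^j]$. Start with $W_0(x)=d(o,x)$, $G_0=\{o\}$, $\psi_0=0$ and $Z_0=o$. Task $j$ is processed as follows.
\begin{enumerate}
\item In each space $M_i$, give the point $q^j_i$ with weight $\eta h_j$ to the procedure of Lemma~\ref{lem:net}, obtaining a set $P_{i,j}$. Then obtain $\psi_{i,j}$ from Lemma~\ref{lem:noise}. All these procedures use independent randomness. Put $G_j=\prod_iP_{i,j}$ and $\psi_j(x)=\sum_i\psi_{i,j}(x_i)$.
\item Move to a configuration $Z_j$ that minimizes $W_{j-1}+e_j+\psi_j$ over $G_j$, breaking ties by a fixed rule.
\item For $x\in X$, set $W_j(x)=\min_{y\in G_j}\bigl(W_{j-1}(y)+e_j(y)+d(y,x)\bigr)$.
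\end{enumerate}

It remains to choose the tasks. We stay at $o$ until the first request $r$ that $o$ fails, and put $h^*=\min_id_i(o_i,r_i)$. Note that $0<h^*\leq\OPT$. From that request on, we handle $r^t$ by issuing tasks with request $r^t$ and weight $2^{-t}h^*$ until $\Pr[Z_j\text{ fails }r^t]\leq\delta$. The configuration reached is $Y_t$.

The probability in this rule is over all random choices since the start. So the sequence of tasks is determined by the requests, and is not random. Each coordinate of $Y_t$ is an initial or a requested point, so $Y_t$ takes finitely many values.

\subsection{Analysis}

Let $H_j=\sum_id_H(P_{i,j-1},P_{i,j})$. Every point of $G_{j-1}$ is within $H_j$ of $G_j$, and conversely. Say that $x\in X$ is \emph{covered} at task $j$ if $x_i=q^j_i\in P_{i,j}$ for some $i$.

\begin{lemma}\label{lem:wf}
For all $x\in X$, we have $0\leq W_j(x)-W_{j-1}(x)\leq2H_j+h_j\one[x\text{ is not covered at task }j]$.
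\end{lemma}
\begin{proof}
The function $W_{j-1}$ is $1$-Lipschitz, which gives the lower bound. The minimizer $y\in G_{j-1}$ in its definition (or $y=o$, if $j=1$) satisfies $W_{j-1}(x)=W_{j-1}(y)+d(y,x)$. Take $y'\in G_j$ within $H_j$ of $y$. Then
\[
W_{j-1}(y')+d(y',x)\leq W_{j-1}(x)+2H_j ,
\]
which suffices if $x$ is not covered. If $x$ is covered in coordinate $i$, replace $y'_i$ by $x_i$. The new point lies in $G_j$ and satisfies $q^j$. The left-hand side does not increase, since its second term drops by $d_i(y'_i,x_i)$ and its first term grows by at most this much.
\end{proof}

Let $F_j=W_j+\psi_j$. Since $\psi_j(x)+d(y,x)\geq\psi_j(y)$ for all $x,y$, Steps~2 and~3 give
\begin{equation}\label{eq:min}
\min_XF_j=F_j(Z_j)=W_{j-1}(Z_j)+e_j(Z_j)+\psi_j(Z_j).
\end{equation}
In the next two lemmas, consider the first $J$ tasks, for any $J$, and let $T$ be their total weight. By \eqref{eq:netmove},
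\begin{equation}\label{eq:H}
\E\sum_jH_j\leq3nk\eta T=\delta T/16 .
\end{equation}

\begin{lemma}\label{lem:penalty}
$\E\sum_je_j(Z_j)\leq2\OPT/\eta+\delta T/2$.
\end{lemma}
\begin{proof}
By \eqref{eq:min} and Lemma~\ref{lem:noise}(ii), $\min F_j\geq\min F_{j-1}+e_j(Z_j)-H_j$. Also $\min F_0=0$. Let $a^j$ be the configuration in which a fixed optimal solution serves the request of task $j$. Let $U$ be the total weight of the tasks $j$ at which $a^j$ is not covered. Lemma~\ref{lem:wf} gives $W_J(a^J)\leq\OPT+U+2\sum_jH_j$, and Lemma~\ref{lem:noise}(ii) gives $\psi_J(a^J)\leq\sum_jH_j$. Hence
\[
\sum_je_j(Z_j)\leq F_J(a^J)+\sum_jH_j\leq\OPT+U+4\sum_jH_j .
\]
If $a^j$ is not covered, then $a^j_i=q^j_i\notin P_{i,j}$ for some $i$. Summing \eqref{eq:netmiss} over the coordinates and dividing by $\eta$ gives $\E\,U\leq2k\eps T+\OPT/\eta=\delta T/4+\OPT/\eta$. Now apply \eqref{eq:H}.
\end{proof}

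\begin{lemma}\label{lem:move}
$\E\sum_jd(Z_{j-1},Z_j)\leq12k\,n^{2k+2}\,T$.
\end{lemma}
\begin{proof}
Condition on all the candidate sets. This fixes every $W_j$ and $H_j$. By Lemmas~\ref{lem:noise} and~\ref{lem:wf}, $-H_j\leq F_j-F_{j-1}\leq3H_j+h_j$. As $Z_j$ minimizes $F_j$, it follows that $F_{j-1}(Z_j)\leq F_{j-1}(Z_{j-1})+4H_j+h_j$. Take $Z'\in G_{j-1}$ within $H_j$ of $Z_j$. Since $F_{j-1}$ is $\frac32$-Lipschitz,
\[
0\leq F_{j-1}(Z')-F_{j-1}(Z_{j-1})\leq\Delta,\qquad\text{where }\Delta=6H_j+h_j .
\]
Any two distinct $x,y\in G_{j-1}$ are at distance at least $d(x,y)/k$ in some coordinate. Applying Lemma~\ref{lem:noise}(iii) in that coordinate, we get
\[
d(x,y)\cdot\Pr\bigl[|F_{j-1}(x)-F_{j-1}(y)|\leq\Delta\bigr]\leq16kn^2\Delta .
\]
There are at most $n^{2k}/2$ unordered pairs, so $\E\,d(Z_{j-1},Z')\leq8kn^{2k+2}\Delta$. Step $j$ thus has expected cost at most $H_j+8kn^{2k+2}(6H_j+h_j)$. Sum over $j$, remove the conditioning, and use \eqref{eq:H}.
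\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:rand}]
Every task, except the last one of each request, is failed with probability more than $\delta$. These last tasks have total weight at most $h^*$. So at every moment Lemma~\ref{lem:penalty} gives $\delta(T-h^*)\leq2\OPT/\eta+\delta T/2$, and hence
\[
T\leq\frac{6\OPT}{\delta\eta}\leq2n^2\OPT .
\]
In particular, each request produces only finitely many tasks. By Lemma~\ref{lem:move}, the expected cost is at most $24kn^{2k+4}\OPT\leq n^{2k+5}\OPT$. Finally, $n\leq(17k/\delta)^2$.
\end{proof}

\appendix
\section{Lower Bounds}

\subsection{General Metrics}

We prove Theorem~\ref{thm:lb}. As in~\cite{BEK17}, the first $j-1$ servers are used to force server $j$ into a prescribed set. By using many scales of the line, we make the size of this set grow exponentially with each new server. Let $w_j=\tow(j-1)$.

\begin{lemma}\label{lem:gadget}
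Let $M_1=\dots=M_{j-1}=\R$ and let $M_j$ be arbitrary. For every $S\subseteq M_j$ with $1\leq|S|\leq w_j$ and all $K,\eps>0$, there is a finite request sequence $\Gamma_j(S,K,\eps)$ for $j$ servers with the following properties.
\begin{enumerate}[(a)]
\item If server $j$ stays at any one point of $S$, the sequence can be served at cost at most $\eps$, with the other servers starting and ending at $0$.
\item If server $j$ never visits $S$, the other servers pay at least $K$, whatever their initial positions.
\end{enumerate}
\end{lemma}
\begin{proof}
For $j=1$, request the only point of $S$; then (b) is vacuous. To go from $j$ to $j+1$, let $w=w_j$ and write $S=\{p_v:v\in\{0,1\}^w\}$, with repetitions if needed. Choose $\lambda_1,\dots,\lambda_w>0$ one after another, so that with $m_l=\lceil K/\lambda_l\rceil$ we have
\[
2\lambda_l\,m_1\cdots m_{l-1}\leq\frac{\eps}{2w}\qquad\text{for all }l.
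\]
For a binary string $v$ of length at most $w$, let $x_v=\sum_{l\leq|v|}v_l\lambda_l$, a point of $M_j=\R$. Define sets $A_v$ by $A_\emptyset=\emptyset$, $A_{v0}=A_v\cup\{x_{v1}\}$ and $A_{v1}=A_v\cup\{x_{v0}\}$.

For $|v|=w$, let $\tau_v$ be the sequence $\Gamma_j(A_v,K,\eps')$ with $p_v$ appended to each request as coordinate $j+1$. For $|v|=l-1<w$, let $\tau_v=(\tau_{v0}\tau_{v1})^{m_l}$. The required sequence is $\tau_\emptyset$. It consists of $N=2^wm_1\cdots m_w$ blocks $\tau_v$ with $|v|=w$, and we take $\eps'=\eps/(2N)$.

For (a), let server $j+1$ stay at $p_y$. It serves all copies of $\tau_y$. For each proper prefix $v$ of $y$, server $j$ handles a copy of $\tau_v$ as follows. Let $v'$ be the next longer prefix of $y$, and $v''$ the other one-bit extension of $v$. The server moves from $x_v$ to $x_{v'}$, acts recursively during each copy of $\tau_{v'}$, and waits at $x_{v'}$ during each copy of $\tau_{v''}$. At the end it returns to $x_v$. In total it pays at most $\sum_l2\lambda_lm_1\cdots m_{l-1}\leq\eps/2$. During any block $\tau_v$ with $v\neq y$ it waits at a point of $A_v$, so the first $j-1$ servers pay at most $N\eps'=\eps/2$.

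For (b), server $j+1$ satisfies no request. Suppose that the others pay less than $K$. We claim that server $j$ visits $A_v$ during every copy of every $\tau_v$. For $|v|=w$ this follows from (b) for $j$ servers. Assume it for $v0$ and $v1$, which have length $l$. If server $j$ avoided $A_v$ during a copy of $\tau_v$, it would visit $x_{v1}$ in each $\tau_{v0}$ and $x_{v0}$ in each $\tau_{v1}$, paying at least $m_l\lambda_l\geq K$. This proves the claim, and $A_\emptyset=\emptyset$ gives a contradiction.
\end{proof}

In \emph{chasing sets of size $w$}, a single player must visit each of an online sequence of sets $S_1,S_2,\dots$, each of at most $w$ points. We use three known lower bounds for this problem.
\begin{itemize}
\item On any space with more than $w$ points, the deterministic ratio is at least $w$. This is the bound of~\cite{MMS90} for $w$ servers on $w+1$ points, with the player as the uncovered point.
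\item On some space, the deterministic ratio is at least $2^{w-2}$~\cite{FFK98}; see also~\cite{CT26}.
\item On some space, the randomized ratio is $\Omega(w^2)$~\cite{BCR23}.
\end{itemize}

\begin{proof}[Proof of Theorem~\ref{thm:lb}]
Let $\ALG$ be $\rho$-competitive on $\R^{k-1}\times M_k$, with the first $k-1$ servers starting at $0$. It suffices to build a $\rho$-competitive player for sets of size $w_k$ in $M_k$.

Given $S_t$, feed $\Gamma_k(S_t,K_t,2^{-t})$ to $\ALG$, where $K_t$ exceeds twice the diameter of $\{o_k\}\cup S_1\cup\dots\cup S_t$. If server $k$ visits a point of $S_t$, the player moves there. Otherwise the player makes a round trip to $S_t$, at cost at most $K_t$. The moves of the first kind cost at most what server $k$ pays. By (b), the round trips cost at most what the other servers pay. By (a), the optimum of the server instance exceeds the optimum of the chasing instance by at most $1$.
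\end{proof}

\subsection{Uniform Metrics}

We prove Theorem~\ref{thm:unif}. As in the randomized lower bounds of \cite{BJS19,Hwa26}, we confine the algorithm to configurations that are far apart. Here we need $\Omega(2^k)$ of them, and we must be able to forbid each one separately.

Let $\Sigma$ be a finite alphabet whose letters come in \emph{opposite} pairs $\{a,\bar a\}$. Configurations and requests are words over $\Sigma$, the distance $d$ is the Hamming distance, and logarithms are binary. Let $\bar x$ be the word $x$ with every letter replaced by its opposite. Words $x$ and $y$ are \emph{opposed} if $y_i=\bar x_i$ for some $i$, that is, if $y$ satisfies $\bar x$. Let $*$ be an extra letter with no opposite.

A set $\cA\subseteq\Sigma^\ell$ is a \emph{$D$-trap} if
\begin{itemize}
\item any two of its words are opposed and at distance at least $D$, and
\item every $y\in(\Sigma\cup\{*\})^\ell\setminus\cA$ fails some request in $\Sigma^\ell$ that all words of $\cA$ satisfy.
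\end{itemize}
We call a request \emph{harmless} if all words of $\cA$ satisfy it.

\begin{lemma}\label{lem:trap}
If $\cA\subseteq\Sigma^k$ is a $D$-trap, with $D\leq k$ an integer, then the deterministic ratio on $k$ copies of the uniform metric on $\Sigma$ is at least $D|\cA|/2$.
\end{lemma}
\begin{proof}
The adversary plays in rounds. It first issues harmless requests that $\ALG$ fails, until $\ALG$ is at some $x\in\cA$. If this never happens, $\ALG$ is not competitive. It then issues $D$ more requests, stopping early if $\ALG$ reaches $\cA\setminus\{x\}$. Each of them is $\bar x$ if $\ALG$ is at $x$, and otherwise a harmless request that $\ALG$ fails. Whether or not the round stops early, $\ALG$ pays at least $D$.

Keep one offline solution at each word of $\cA$. Those not at $x$ satisfy all requests of the round. The second part of the round has fewer than $k$ harmless requests. For each of them, mark one coordinate where it agrees with $x$. The solution at $x$ serves the second part by changing one unmarked letter to its opposite, and then returns to $x$. So all the solutions together pay $2$ per round. After $m$ rounds, $\ALG$ has paid at least $mD$, while $\OPT\leq k+2m/|\cA|$.
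\end{proof}

A \emph{tiling code} of length $\ell$ is a set of $2^\ell$ pairwise opposed words in $\Sigma^\ell$. A \emph{selection} chooses, in each coordinate, one letter from each opposite pair. It selects a word if it chooses all its letters. A uniformly random selection selects a given word with probability $2^{-\ell}$, and never selects two opposed words. Hence
\begin{equation}\label{eq:sel}
\text{every selection selects exactly one word of a tiling code.}
\end{equation}
Mackey's counterexample to Keller's conjecture~\cite{Mac02} is a tiling code $\cK$ of length $8$, over four letters, in which any two words are at distance at least $2$. We amplify its distance by block substitution, a technique of Lagarias and Shor~\cite{LS92,LS94}.

\begin{lemma}\label{lem:codes}
For all large $j$, there is a tiling code with minimum distance at least $2^j$ whose length $\ell$ and alphabet $\Sigma$ satisfy $|\Sigma|\leq\ell$ and $\log\log\ell\leq j^2$.
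\end{lemma}
\begin{proof}
Let $\cC\subseteq\Sigma^\ell$ be a tiling code with $|\Sigma|\leq\ell$ and minimum distance at least $D$. Call two distinct words \emph{close} if their distance is less than $2D$. A ball of radius $2D-1$ contains at most $\ell^{4D-2}$ words. So greedy coloring gives a map $\chi:\cC\to\mathbb{F}_2^c$, with $2^c\leq\ell^{4D}$, under which close words have different colors. We show how to reduce $c$ by one.

Let $\beta(x)$ be the first bit of $\chi(x)$, and $\chi'(x)$ the remaining bits. Write the letters of $\cK$ as pairs in $\{0,1\}^2$, with $(e,0)$ opposite to $(e,1)$. For $e\in\{0,1\}$, let $x[e]$ be the word $x$ written in copy $e$ of two disjoint copies of $\Sigma$. Let $\cC'$ consist of the concatenations
\[
x^1[e_1]\cdots x^8[e_8]\qquad\text{with }x^1,\dots,x^8\in\cC\text{ and }\bigl((e_i,\beta(x^i))\bigr)_{i\leq8}\in\cK .
\]
We call the corresponding word of $\cK$ the \emph{outer word}.

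Two distinct words of $\cC'$ have a block with the same $e_i$ and different $x^i$. This is clear if their outer words are equal, and otherwise it holds because the outer words are opposed. So the words of $\cC'$ are pairwise opposed. To count them, pick $x^{i,e}\in\cC$ for all $i\leq8$ and $e\in\{0,1\}$. By \eqref{eq:sel} for $\cK$, exactly one choice of $e_1,\dots,e_8$ puts $x^{1,e_1}[e_1]\cdots x^{8,e_8}[e_8]$ in $\cC'$. Each word of $\cC'$ arises from $|\cC|^8$ of the $|\cC|^{16}$ picks. So $|\cC'|=2^{8\ell}$, and $\cC'$ is a tiling code.

Each block in which two words differ contributes at least $D$ to their distance. So $\cC'$ has minimum distance at least $D$, and close words differ in exactly one block $i$. Their outer words are then equal, since $\cK$ has minimum distance at least $2$. Their $i$th blocks are thus close words of $\cC$ with equal $\beta$, and hence with different $\chi'$. Therefore the $(c-1)$-bit color $\sum_i\chi'(x^i)$ separates the close words of $\cC'$.

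After $c$ such steps, no close words remain. The minimum distance is now at least $2D$, the length is $8^c\ell\leq\ell^{16D}$, and the alphabet has $2^c|\Sigma|\leq8^c\ell$ letters. Start from $\cK$ and apply this with $D=2,4,\dots,2^{j-1}$. The final length satisfies $\log\log\ell\leq2+\sum_{i=1}^{j-1}(i+4)\leq j^2$ for large $j$.
\end{proof}

\begin{lemma}\label{lem:closed}
A tiling code $\cC\subseteq\Sigma^\ell$ with $|\Sigma|\leq\ell$ and minimum distance at least $D$ contains a $D$-trap of size at least $2^\ell/4$, provided that $2^{D/4-1}\geq2\log\ell+3$.
\end{lemma}
\begin{proof}
For $y\in(\Sigma\cup\{*\})^\ell\setminus\cC$, let $N(y)$ be the set of words of $\cC$ not opposed to $y$. Condition a random selection on choosing all letters of $y$ other than $*$. Then \eqref{eq:sel} gives
\[
\sum_{z\in N(y)}2^{-d(y,z)}=1 .
\]
Let $m\geq1$ be the distance from $y$ to $N(y)$, so that $|N(y)|\geq2^m$. At most one word of $\cC$ is at distance less than $D/2$ from $y$, and it contributes at most $1/2$ to the sum. So also $|N(y)|\geq2^{D/2-1}$. Taking the geometric mean gives $|N(y)|\geq m\,2^{D/4-1}\geq m(2\log\ell+3)$.

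Keep each word of $\cC$ independently with probability $1/2$, and call $y$ \emph{bad} if all of $N(y)$ is kept. At most $2^\ell\ell^{2m}$ words $y$ have a given value of $m$. So the expected number of bad words is at most $2^\ell\sum_{m\geq1}8^{-m}<2^\ell/4$. For each bad $y$, discard one word of $N(y)$. For some outcome, the remaining set $\cA$ has size at least $2^\ell/4$.

If $y\notin\cC$, take $z\in N(y)\setminus\cA$. If $y\in\cC\setminus\cA$, take $z=y$. In both cases $\bar z$ is harmless and $y$ fails it.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:unif}]
For large $k$, let $j=\lfloor\sqrt{\log\log k}\rfloor$ and $D=2^j$. The code of Lemma~\ref{lem:codes} has $D\leq\ell\leq k$ and $\log\ell\leq2^{j^2}$. So Lemma~\ref{lem:closed} applies and gives a $D$-trap of length $\ell$ and size at least $2^\ell/4$.

We can increase the length of a trap by one and double its size. Take copies $\cA_0,\cA_1$ over disjoint alphabets and two new opposite letters $a_0,a_1$, and let $\cA'=a_0\cA_0\cup a_1\cA_1$. Words from different halves are opposed and differ in every coordinate. Let $ay\notin\cA'$, where $a$ is a letter. Then for some $e\in\{0,1\}$ we have $a\neq a_{1-e}$ and $y\notin\cA_e$. Reading the letters outside the alphabet of $\cA_e$ as $*$, take a request $r$ that is harmless for $\cA_e$ and that $y$ fails. Then $a_{1-e}r$ is harmless for $\cA'$, and $ay$ fails it. So $\cA'$ is a $D$-trap.

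Repeating this gives a $D$-trap of length $k$ and size at least $2^k/4$. By Lemma~\ref{lem:trap}, the competitive ratio is at least $2^{k+j-3}$.
\end{proof}

\end{document}
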